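\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}

\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PO}{\mathrm{P}\Omega}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\PGaL}{\mathrm{P}\Gamma\mathrm{L}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\title{On the recognition of the Hall property $\E_\pi$ from the character table}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

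\begin{abstract}
For a set $\pi$ of primes, a finite group is called an $\E_\pi$-group if it has a $\pi$-Hall subgroup. In contrast to the Sylow property $\D_\pi$, the property $\E_\pi$ is not determined by the composition factors. We prove that it is determined by the character table: two finite groups with the same character table have Hall subgroups of the same orders. This answers Brauer's Problem 11 for the existence of Hall subgroups.
\end{abstract}

\section{Introduction}

In what follows $G$ is a finite group, $\pi$ is a set of primes, and $\pi'$ is its complement. A {\it $\pi$-Hall subgroup} of $G$ is a subgroup whose order involves only primes from $\pi$ and whose index involves only primes from $\pi'$.

We use the notation of P.~Hall \cite{Hall} for the three parts of Sylow's theorem. Thus $G\in\E_\pi$ means that $G$ has a $\pi$-Hall subgroup, $G\in\C_\pi$ means that these subgroups form exactly one conjugacy class, and $G\in\D_\pi$ means that all maximal $\pi$-subgroups of $G$ are conjugate.

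The strongest of these properties is the best understood. It depends only on the composition factors \cite[Theorem~7.7]{RV06}, and N.Ch.~Manzaeva \cite{Man} completed the proof that it passes to overgroups of $\pi$-Hall subgroups. The existence property is less well behaved. The groups $\PSL_2(7)\times 2$ and $\PGL_2(7)$ have the same chief factors, but only the first has a $\{2,3\}$-Hall subgroup. So a finer invariant is needed to decide whether $G\in\E_\pi$.

Problem 11 in R.~Brauer's list \cite{Brauer} asks what the character table of a group says about the existence of subgroups. For Hall subgroups it takes the following form.

\bigskip
\noindent{\bfseries Problem 1.} Does the character table of $G$ determine whether $G\in\E_\pi$?
\bigskip

Several partial answers are known. W.~Kimmerle, R.~Lyons, R.~Sandling and D.N.~Teague showed that the table determines the chief factors \cite{KLST,KS}. Hence it determines $\D_\pi$. It also determines $\E_\pi$ when $2\notin\pi$ or $3\notin\pi$, since then $\E_\pi$ depends only on the composition factors (see \cite{VR11}). Kimmerle and Sandling \cite{KS} proved that the table detects abelian Hall subgroups. Explicit tests for nilpotent and abelian Hall subgroups were found by A.~Beltr\'an et al.\ \cite{BFM}. These results concern properties that can be decided from the composition factors or that force $\D_\pi$. We know of no earlier answer for $2,3\in\pi$, even for $p$-complements.

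We solve Problem 1 for all groups and all sets of primes.

\begin{thm}{\em(Main theorem)}\label{main}
If finite groups $G$ and $G^*$ have the same character table, then for every set $\pi$ of primes $G\in\E_\pi$ if and only if $G^*\in\E_\pi$.
\end{thm}

\begin{cor}
The character table of $G$ determines the orders of all Hall subgroups of $G$ and the orders of all solvable Hall subgroups of $G$. In particular, it determines the primes $p$ for which $G$ has a $p$-complement.
\end{cor}

By the criterion of F.~Gross \cite{Gross86} and D.O.~Revin and E.P.~Vdovin \cite{RV11}, the property $\E_\pi$ depends on the groups $\Aut_G(S)$ of automorphisms induced by $G$ on its composition factors $S$. These groups are sections of $G$, and they are in general not quotients of $G$, so their tables are not part of the table of $G$. We overcome this in two stages.

First we show that the obstruction to the existence of a Hall subgroup is always visible in the fusion of elements. Call a nonabelian simple $\E_\pi$-group $S$ {\it $\pi$-unstable} if no conjugacy class of its $\pi$-Hall subgroups is invariant under $\Aut(S)$. Below, $q$ is a power of a prime $p$.

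\begin{thm}\label{fusion}
Choose a simple direct factor $S$ in each nonabelian factor of a chief series of $G$, and put $A=\Aut_G(S)$. Then $G\in\E_\pi$ if and only if every such $S$ satisfies $\E_\pi$ and every $\pi$-unstable $S$ satisfies the relevant condition below.
\begin{enumerate}[{\em(1)}]
\item $S=\PSL_n(q)$, $n\ge3$, $p\in\pi$: there is no $i\ge0$ such that every $p'$-element $x\in S$ is $A$-conjugate to $x^{-p^i}$.
\item $S$ is $\PSp_{2n}(q)$ with $n\ge1$, $\Omega_7(q)$, $\Omega_9(q)$ or $\PO_8^+(q)$, and $p\notin\pi$: the group $A$ stabilizes an $S$-class of regular unipotent elements.
\item $S$ is $\PSL_4(q)$ or $\PSU_4(q)$, and $p\notin\pi$: the group $A$ stabilizes an $S$-class of unipotent elements with two Jordan blocks of size $2$.
\end{enumerate}
Every $\pi$-unstable group occurs in one of these three items.
\end{thm}

Then we show that the table can see inside a chief factor.

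\begin{thm}\label{factors}
Suppose that $G$ and $G^*$ have the same character table. Let $N=S_1\times\dots\times S_n$ be a minimal normal subgroup of $G$ with nonabelian simple factors $S_i$, and let $N^*$ be the corresponding normal subgroup of $G^*$. Then $N^*=T_1\times\dots\times T_n$ with $T_i$ simple and $|T_i|=|S_i|$. The classes of $G$ in $S_1\cup\dots\cup S_n$ correspond exactly to the classes of $G^*$ in $T_1\cup\dots\cup T_n$.
\end{thm}

The proof of Theorem~\ref{factors} uses Y.~Egawa's characterization of Hamming graphs \cite{Egawa} and is independent of the classification of finite simple groups. Theorems \ref{main} and \ref{fusion} depend on the classification, mainly through the description of Hall subgroups of simple groups completed in \cite{RV10}. We do not decide whether the table determines the conjugacy property $\C_\pi$ when $2,3\in\pi$.

\section{Notation and preliminary results}

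All groups are finite. Notation for classical groups follows \cite{KL}. We write $q=p^f$, $\PSL_n^+(q)=\PSL_n(q)$ and $\PSL_n^-(q)=\PSU_n(q)$, and $\eta,\varepsilon$ denote signs. The symmetric and alternating groups of degree $n$ are $\Sym_n$ and $\Alt_n$. For a simple group $S$ of Lie type, $\widehat S$ is its group of inner-diagonal automorphisms.

If $S$ is a simple direct factor of a nonabelian chief factor $N/M$ of $G$, then $\Aut_G(S)=N_{G/M}(S)/C_{G/M}(S)$. We regard it as a group between $S$ and $\Aut(S)$. A {\it Hall class} of $S$ is an $S$-conjugacy class of $\pi$-Hall subgroups of $S$.

\begin{lem}\label{hall}
Let $N$ be a normal subgroup of $G$.
\begin{enumerate}[{\em(a)}]
\item If $H$ is a $\pi$-Hall subgroup of $G$, then $H\cap N$ and $HN/N$ are $\pi$-Hall subgroups of $N$ and $G/N$ {\em\cite[Lemma~1]{Hall}}.
\item If $G\in\E_\pi$, then $G=N\,N_G(K)$ for some $\pi$-Hall subgroup $K$ of $N$ {\em\cite{RV14}}.
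\item Two $\pi$-Hall subgroups of $G$ are conjugate if $2\notin\pi$ {\em\cite{Gross87}}, or if they have Sylow towers for the same ordering of the primes {\em\cite[Theorem~A1]{Hall}}.
\item $G$ has a solvable $\pi$-Hall subgroup if and only if $G\in\E_{\{r,s\}}$ for all $r,s\in\pi$ {\em\cite{BK}}.
\end{enumerate}
\end{lem}

Groups $G$ and $G^*$ {\it have the same character table} if there are bijections between their classes and between their irreducible characters that preserve all character values. We fix such bijections. For a union $X$ of classes of $G$, we write $X^*$ for the corresponding subset of $G^*$.

\begin{lem}\label{table}
Let $G$ and $G^*$ have the same character table.
\begin{enumerate}[{\em(a)}]
\item The map $X\mapsto X^*$ preserves cardinalities and the structure constants of the class algebra. It commutes with the power map $x\mapsto x^k$ on classes for every $k$ coprime to $|G|$.
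\item It induces an isomorphism of the lattices of normal subgroups, and $G/M$ and $G^*/M^*$ have the same character table for every $M\trianglelefteq G$.
\item The orders of elements in corresponding classes have the same prime divisors.
\item Corresponding chief factors of $G$ and $G^*$ are isomorphic.
\end{enumerate}
\end{lem}

Items (a) and (b) are standard, (c) is a theorem of G.~Higman \cite[Theorem~8.21]{Isaacs}, and (d) is due to \cite{KLST,KS}.

The {\it Hamming graph} $H(n,m)$ has as vertices the words of length $n$ over an alphabet of size $m$. Two words are adjacent if they differ in exactly one position. The maximal cliques, called {\it lines}, have $m$ vertices and fall into $n$ {\it directions}, one for each position. Each vertex lies on exactly one line of each direction, and automorphisms of the graph permute the directions.

\begin{lem}{\em\cite{Egawa}}\label{egawa}
If $m\ne4$, then every distance-regular graph with the intersection array of $H(n,m)$ is isomorphic to $H(n,m)$.
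\end{lem}

The next lemma records what we need from the classification of Hall subgroups in simple groups. For $2,3\in\pi$ the lists are given in \cite{Rev99,RV06,RV10} and are collected in the appendix of \cite{VR11}.

\begin{lem}\label{unstable}
Let $S$ be $\pi$-unstable. Then $2,3\in\pi$ and one of the following holds.
\begin{enumerate}[{\em(I)}]
\item $S=\PSL_n(q)$, $n\ge3$, $p\in\pi$, and every $\pi$-Hall subgroup of $S$ is a proper parabolic subgroup that is not a Borel subgroup.
\item $S=\PSp_{2n}(q)$, $n\ge1$, and $p\notin\pi$. The group $\PSL_2(q)$ has exactly two Hall classes. They are interchanged by $\PGL_2(q)$, and their members are isomorphic to $\Sym_4$ or $\Alt_5$. The $\pi$-Hall subgroups of $\Sp_{2n}(q)$ are, up to conjugacy, those of $M=\SL_2(q)\wr\Sym_n$. Two of the latter are conjugate in $\Sp_{2n}(q)$ only if they are conjugate in $M$.
\item $S=\Omega_7(q)$ or $\Omega_9(q)$, $p\notin\pi$, and $q\equiv\pm3\pmod 8$. There are exactly two Hall classes, and $\widehat S$ interchanges them.
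\item $S=\PO_8^+(q)$, $p\notin\pi$, and $q\equiv\pm3\pmod 8$. There are exactly four Hall classes, and $\widehat S/S$ permutes them regularly.
\item $S=\PSL_4^\eta(q)$, $p\notin\pi$, and $q\equiv5\eta\pmod 8$. There are exactly two Hall classes, $\widehat S$ interchanges them, and their members have order $2^7\cdot3^2\cdot5$.
\end{enumerate}
\end{lem}

\begin{proof}
We explain how the statement is read off from the cited results. Clearly $S$ is not a $\pi$-group. By Lemma~\ref{hall}(c) we have $2\in\pi$. If $3\notin\pi$, then the $\pi$-Hall subgroups of $S$ have Sylow towers \cite{RV06}, and Lemma~\ref{hall}(c) makes every Hall class invariant. So $2,3\in\pi$.

A Hall class is invariant if it is the only one of its isomorphism type. By the lists, this excludes the alternating and sporadic groups, the Tits group, and the exceptional groups with $p\notin\pi$.

Let $p\in\pi$. A $\pi$-Hall subgroup is then parabolic or lies in a Borel subgroup. In the second case its class is invariant, because Borel subgroups are solvable and conjugate. Outside the linear groups, the remaining parabolic Hall subgroups are stabilizers of singular points in $\PO_{2l}^\pm(q)$, with $l\ge5$ for the sign $+$. Their class is invariant. This leaves (I).

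Let $p\notin\pi$ and $S=\PSp_{2n}(q)$. The assertions about $M$ in (II) hold for every symplectic $\E_\pi$-group \cite{RV10}. In $\PSL_2(q)$, dihedral Hall subgroups form at most one class, and so do Hall subgroups isomorphic to $\Alt_4$. The only other possibility is the pair of classes described in (II). Suppose that $\SL_2(q)$ has a $\pi$-Hall subgroup $K$ whose class is invariant, and let $R$ be a $\pi$-Hall subgroup of $\Sym_n$. Then $K\wr R$ gives an invariant class of $S$, since the diagonal and field automorphisms can be chosen to act identically on the $n$ factors of $M$. So (II) holds.

For the other classical groups with $p\notin\pi$, the lists contain four kinds of subgroups besides those in (III)--(V). Each kind yields an invariant class.
\begin{enumerate}[(i)]
\item Hall subgroups of certain torus normalizers. These form one class.
\item Special subgroups in dimension $11$. These also form one class.
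\item Two special classes in $\PO_{12}^-(q)$. They occur only if $2$ and $3$ are the only primes in $\pi$ dividing $|S|$ and $q\equiv\varepsilon\pmod{12}$. In that case the subgroup of type $(\Or_2^\varepsilon(q)\wr\Sym_5)\times\Or_2^{-\varepsilon}(q)$ contains a Hall subgroup of kind (i).
\item Subgroups of $\SL_n^\eta(q)$ lying in a subgroup of type $\GL_2^\eta(q)\wr\Sym_{[n/2]}$, where $\GL_2^\eta(q)\in\E_\pi$. Each class of $\pi$-Hall subgroups of $\GL_2^\eta(q)$ is determined by its isomorphism type. Using the same class in every block, we obtain a $\pi$-Hall subgroup $X$ of $\GL_n^\eta(q)$ with an invariant class. The group $X$ covers the $\pi$-part of the determinant group. The $\pi'$-part is covered by matrices that are scalar on the sum of one $X$-orbit of blocks and trivial elsewhere, since the dimension of this sum is a $\pi$-number. These matrices centralize $X$. Hence the $\SL_n^\eta(q)$-class of $X\cap\SL_n^\eta(q)$ is invariant.\qedhere
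\end{enumerate}
\end{proof}

\begin{lem}\label{regular}
Let $S$ be $\PSp_{2n}(q)$ with $n\ge1$, $\Omega_7(q)$, $\Omega_9(q)$ or $\PO_8^+(q)$, where $p\ge5$. Let $l$ be the rank of $S$, and let $S\le A\le\Aut(S)$.
\begin{enumerate}[{\em(a)}]
\item The $S$-classes of regular unipotent elements have size $|S|/q^l$ and are permuted regularly by $\widehat S/S$.
\item $A$ stabilizes one of these classes if and only if $A$ has an orbit of length $|S|/q^l$ on the $p$-elements of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The prime $p$ is good. So the regular unipotent elements form one $\widehat S$-class, and their centralizers in $\widehat S$ have order $q^l$ \cite[\S5.1]{Carter}. These centralizers lie in $S$, and (a) follows.

The number of $p$-elements of $S$ is $Q=|S|_p^2$ \cite[Theorem~6.6.1]{Carter}. The number of regular ones is
$$|\widehat S|/q^l=Q\prod_{i=1}^l(1-q^{-d_i}),$$
where the degrees $d_i$ are $2,4,\dots,2l$ or $2,4,4,6$. We have $\sum q^{-d_i}\le\frac1{24}+\frac1{625}<\frac1{20}$. Hence fewer than $Q/20$ of the $p$-elements are nonregular, while $|S|/q^l>Q/5$ because $|\widehat S:S|\le4$. The set of regular unipotent elements is $\Aut(S)$-invariant. So an orbit of $p$-elements of length $|S|/q^l$ consists of regular elements and is a single $S$-class. This gives (b).
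\end{proof}

\section{Proof of the main theorem}

We prove Theorem~\ref{factors} in Step 1 and Theorem~\ref{fusion} in Steps 2--5. Step 6 combines them.

\bigskip
{\bf Step 1.} Theorem~\ref{factors} holds.

\begin{proof}
Put $m=|S_1|$. Let $U_j$ be the set of elements of $N$ with exactly $j$ nontrivial coordinates. Each $U_j$ is a union of $G$-classes and is closed under inversion. Identifying a set with its sum in $\mathbb ZG$, and putting $U_{-1}=U_{n+1}=0$, we have
\begin{equation}\label{array}
U_1U_j=(n-j+1)(m-1)\,U_{j-1}+j(m-2)\,U_j+(j+1)\,U_{j+1}.
\end{equation}
By Lemma~\ref{table}(a), the sets $U_j^*$ partition $N^*$, are closed under inversion, and satisfy the same identities. Also $U_0^*=\{1\}$.

Let $\Gamma$ be the graph on $N^*$ in which $x$ and $y$ are adjacent when $xy^{-1}\in U_1^*$. By \eqref{array}, a vertex in $U_j^*$ has $j$ neighbors in $U_{j-1}^*$, $j(m-2)$ in $U_j^*$, $(n-j)(m-1)$ in $U_{j+1}^*$, and no others. So $U_j^*$ is the sphere of radius $j$ about $1$. As $\Gamma$ is vertex-transitive, it is distance-regular with the intersection array of $H(n,m)$. Since $m\ge60$, Lemma~\ref{egawa} gives $\Gamma\simeq H(n,m)$.

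Left and right translations by $N^*$ and conjugations by $G^*$ are automorphisms of $\Gamma$. The action of right translations on the directions is a homomorphism $N^*\to\Sym_n$ whose kernel is normal in $G^*$. It is not injective, because $r^n$ does not divide $n!$ for any prime $r$, whereas $|N^*|=m^n$. By Lemma~\ref{table}(b), $N^*$ is a minimal normal subgroup. Hence right translations fix every direction. The same argument applies to left translations.

Let $T_i$ be the line of direction $i$ through $1$. For $a\in N^*$, both $T_ia$ and $aT_i$ are the line of direction $i$ through $a$. So $T_ia=aT_i$ for all $a\in N^*$, and $T_ia=T_i$ for $a\in T_i$. Thus $T_i$ is a normal subgroup of $N^*$ of order $m$. The union of the $T_i$ is $U_1^*\cup\{1\}$, which generates $N^*$. Comparing orders, we get
$$N^*=T_1\times\dots\times T_n.$$

The order of $N^*$ is not a prime power, so $N^*$ is a direct product of some number $n^*$ of nonabelian simple groups. We have shown that $n^*\ge n$. Exchanging the roles of $G$ and $G^*$ gives $n\ge n^*$. Therefore each $T_i$ is simple.
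\end{proof}

Call a group $A$ with $S\le A\le\Aut(S)$ {\it admissible} if it stabilizes some Hall class of $S$. The next step is a form of the criterion from \cite{Gross86,RV11}. We include the short proof.

\bigskip
{\bf Step 2.} $G\in\E_\pi$ if and only if all the groups $A$ in Theorem~\ref{fusion} are admissible.

\begin{proof}
Let $G\in\E_\pi$. By Lemma~\ref{hall}(a), we may assume that $S$ is a simple factor of a minimal normal subgroup $N$. Take $K$ as in Lemma~\ref{hall}(b). Then $K\cap S$ is a $\pi$-Hall subgroup of $S$. For $g\in N_G(S)$ there is $x\in N$ with $K^g=K^x$. So $(K\cap S)^g=(K\cap S)^x$, and this subgroup is $S$-conjugate to $K\cap S$. Thus $A$ is admissible.

For the converse we use induction on $|G|$. Let $N$ be the lowest nontrivial term of the chief series, so that $G/N\in\E_\pi$. We claim that $N$ has a $\pi$-Hall subgroup $K$ with $G=N\,N_G(K)$. If $N$ is abelian, take $K=N$ or $K=1$. Otherwise write $N=S^{g_1}\times\dots\times S^{g_n}$, choose $K_1$ in an $A$-invariant Hall class of $S$, and put $K=K_1^{g_1}\times\dots\times K_1^{g_n}$. For $g\in G$ we have $g_ig\in N_G(S)g_j$ for some $j$, and then $K_1^{g_ig}$ is $S^{g_j}$-conjugate to $K_1^{g_j}$. So $K^g$ is $N$-conjugate to $K$, and the claim follows.

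Let $L$ be the preimage in $N_G(K)$ of a $\pi$-Hall subgroup of $N_G(K)/N_N(K)\simeq G/N$. By the Schur--Zassenhaus theorem, the normal $\pi'$-subgroup $N_N(K)/K$ has a complement $H/K$ in $L/K$. Then $H$ is a $\pi$-Hall subgroup of $G$.
\end{proof}

If $S\notin\E_\pi$, then no $A$ is admissible. If $S\in\E_\pi$ is not $\pi$-unstable, then every $A$ is admissible. So in Steps 3--5 we assume that $S$ is $\pi$-unstable and $S\le A\le\Aut(S)$, and we refer to the cases of Lemma~\ref{unstable}. Note that $p\ge5$ in cases (II)--(V).

\bigskip
{\bf Step 3.} In case (I), $A$ is admissible if and only if condition (1) holds.

\begin{proof}
The subgroup $\PGaL_n(q)$ has index $2$ in $\Aut(S)$ and stabilizes every class of parabolic subgroups. Since $S$ is $\pi$-unstable, $A$ is admissible if and only if $A\le\PGaL_n(q)$.

Suppose that $A$ contains an element $\alpha\notin\PGaL_n(q)$. Then $\alpha$ is a product of an inner-diagonal automorphism, the inverse-transpose map, and the map raising matrix entries to some power $p^i$. Lift a $p'$-element of $S$ to a semisimple matrix $x\in\SL_n(q)$. The matrices $x^\alpha$ and $x^{-p^i}$ are semisimple and have the same eigenvalues, so they are conjugate in $\GL_n(q)$. They are also conjugate in $\SL_n(q)$, because the centralizer of a semisimple matrix contains matrices of every nonzero determinant. Hence (1) fails.

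Now suppose that $A\le\PGaL_n(q)$ and that (1) fails for some $i$. Let $\xi$ generate the group of elements of norm $1$ in $\F_{q^n}^\times$, and let $x\in S$ be induced by multiplication by $\xi$. The order of $\xi$ modulo $\F_q^\times$ is
$$m=\frac{q^n-1}{(q-1)d},\qquad d=\gcd(n,q-1).$$
Comparing the eigenvalues of $x^{-p^i}$ with those of an $A$-conjugate of $x$, we obtain $-p^i\equiv p^j\pmod m$ for some $j\ge0$. Since $p^{nf}\equiv1\pmod m$, there is $h$ with $0\le h<nf$ and
$$p^h\equiv p^{nf-h}\equiv-1\pmod m.$$
Consequently $m\le q^{n/2}+1$.

If $n\ge4$, then $m\ge(q^n-1)/(q-1)^2>q^{n-2}+q^{n-3}>q^{n/2}+1$, a contradiction. If $n=3$, then a $\pi$-Hall subgroup has index $q^2+q+1$. This number is coprime to $3$, so $d=1$ and $m=q^2+q+1>q^{3/2}+1$, again a contradiction.
\end{proof}

{\bf Step 4.} In cases (II)--(IV), $A$ is admissible if and only if condition (2) holds.

\begin{proof}
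{\it Case} (II). Let $\varphi$ raise matrix entries to the power $p$. Let $\delta$ be induced by a similarity that acts as $\mathrm{diag}(\lambda,1)$ on each of the $n$ planes permuted by $M$, where $\lambda$ is a nonsquare. Then $B=S\langle\varphi\rangle$ has index $2$ in $\Aut(S)=B\langle\delta\rangle$. Some regular unipotent element is defined over $\F_p$. By Lemma~\ref{regular}(a), $B$ is therefore the stabilizer of each of the two regular unipotent classes. We must show that $A$ is admissible exactly when $A\le B$.

The automorphism $\varphi$ stabilizes both Hall classes of $\PSL_2(q)$. This is clear if $f$ is odd. If $f$ is even, then $8$ divides $|\PSL_2(q)|$, so the Hall subgroups are isomorphic to $\Sym_4$. One of them lies in the subgroup $\PGL_2(p)$, which $\varphi$ centralizes. Hence $B$ stabilizes the class of $K\wr R$, where $K$ and $R$ are $\pi$-Hall subgroups of $\SL_2(q)$ and $\Sym_n$. So every $A\le B$ is admissible.

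Let $H$ be any $\pi$-Hall subgroup of $M$. Label each of the $n$ factors $\SL_2(q)$ by the class of its intersection with $H$. The labels are constant on $H$-orbits. The image of $H$ in $\Sym_n$ contains a Sylow $2$-subgroup, so it has an orbit of length greater than $n/2$. Thus one of the two labels has a strict majority, and this label is unchanged by conjugation in $M$. Each $\delta\varphi^j$ normalizes $M$ and changes all the labels. So the image of $H$ under $\delta\varphi^j$ is not conjugate to $H$ in $M$, and hence not in $\Sp_{2n}(q)$. Therefore no automorphism outside $B$ stabilizes a Hall class.

\smallskip
{\it Cases} (III) {\it and} (IV). Here $f$ is odd, since $q\equiv\pm3\pmod 8$. So $\Out(S)=O\times\langle\varphi\rangle$, where $\varphi$ is a field automorphism of order $f$. The group $O$ has order $2$ in case (III), and $O\simeq\Sym_4$ in case (IV).

Consider an action of $\Out(S)$ in which $\widehat S/S$ is regular. The element $\varphi$ has odd order and centralizes this regular abelian $2$-group, so it acts trivially. The group $O$ acts regularly on two points or naturally on four points. Hence such an action is unique up to equivalence. By Lemmas \ref{unstable} and \ref{regular}(a), the actions on Hall classes and on regular unipotent classes are both of this kind. So $A$ has a fixed point in one if and only if it has a fixed point in the other.
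\end{proof}

{\bf Step 5.} In case (V), the following are equivalent: $A$ is admissible; condition (3) holds; $A$ has exactly two orbits of $p$-elements whose lengths have $p$-part $q$.

\begin{proof}
The nontrivial unipotent elements of $\GL_4^\eta(q)$ have Jordan types $(2,1,1)$, $(2,2)$, $(3,1)$ and $(4)$. The $p$-parts of the corresponding class sizes are $1$, $q$, $q^2$ and $q^3$. These classes split into $1$, $2$, $1$ and $4$ classes of $S$, which are permuted transitively by $\widehat S$. Since $p\ge5$, the $A$-orbits of $p$-elements whose lengths have $p$-part $q$ are exactly the orbits of type $(2,2)$. So the last two statements are equivalent.

Identify $S$ with $\PO_6^\eta(q)$. Put $\Omega=\Omega_6^\eta(q)$, and let $I$ be the image of $\Or_6^\eta(q)$ in $\Aut(S)$. The quotient $\Or_6^\eta(q)/\Omega$ has order $4$. It is generated by a reflection in a vector of square norm and a reflection in a vector of nonsquare norm. As $q\equiv5\eta\pmod 8$, the natural module has an orthonormal basis, $-1\in\Omega$, the element $2$ is a nonsquare in $\F_q$, and $f$ is odd. Thus $I$ is a normal subgroup of index $2f$ in $\Aut(S)$, and it lies in a unique subgroup $B$ of index $2$.

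The group $W=2^6{:}\Sym_6$ of signed permutation matrices contains reflections in vectors of norms $1$ and $2$. So $W\Omega=\Or_6^\eta(q)$. The image of $W\cap\Omega$ in $S$ has order $|W|/8=2^7\cdot3^2\cdot5$. It is therefore a $\pi$-Hall subgroup, and its class is $I$-invariant. Hence $B$ is the stabilizer of each of the two Hall classes.

An element of type $(2,2)$ has type $(3,1,1,1)$ on the $6$-dimensional module, and it fixes a nondegenerate $3$-space pointwise. So it commutes with reflections of both kinds, and its $S$-class is $I$-invariant. Hence $B$ is also the stabilizer of each of the two classes of type $(2,2)$. The first two statements are thus both equivalent to $A\le B$.
\end{proof}

Lemma~\ref{unstable} and Steps 2--5 prove Theorem~\ref{fusion}.

\bigskip
{\bf Step 6.} Theorem~\ref{main} holds.

\begin{proof}
By Lemma~\ref{table}(b), a chief series of $G$ corresponds to a chief series of $G^*$. Take corresponding nonabelian factors. After passing to quotients, we may assume that they are minimal normal subgroups $N$ and $N^*$. By Lemma~\ref{table}(d), their simple factors are isomorphic to the same group $S$. Let $A$ and $A^*$ be the subgroups of $\Aut(S)$ induced by $G$ and $G^*$. By Step 2, it suffices to show that $A$ is admissible if and only if $A^*$ is. We may assume that $S$ is $\pi$-unstable.

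Let $n$ be the number of simple factors of $N$. For $1\ne x\in S$ we have $x^G\cap S=x^A$ and $|x^G|=n|x^A|$. The same formulas hold in $G^*$. So Theorem~\ref{factors} gives a length-preserving bijection between the $A$-orbits and the $A^*$-orbits on $S$. By Lemma~\ref{table}, this bijection preserves the prime divisors of element orders and commutes with $x\mapsto x^k$ for all $k$ coprime to $|G|$.

In case (I), for each $i\ge0$ choose $k$ with $k\equiv-p^i\pmod{|G|_{p'}}$ and $k\equiv1\pmod p$. Then $k$ is coprime to $|G|$, and $x^k=x^{-p^i}$ for all $p'$-elements $x$. So condition (1) holds for $A$ if and only if it holds for $A^*$, and Step 3 applies.

In cases (II)--(IV), Step 4 and Lemma~\ref{regular}(b) express admissibility through the lengths of the orbits on $p$-elements. In case (V), Step 5 does the same. These lengths agree for $A$ and $A^*$.
\end{proof}

The first assertion of the Corollary follows from Theorem~\ref{main}, since $|G|=|G^*|$. The assertion on solvable Hall subgroups follows from Theorem~\ref{main} and Lemma~\ref{hall}(d).

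\end{document}
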